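\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage[capitalise]{cleveref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\crefname{fact}{Fact}{Facts}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\setlist[enumerate]{label={\rm(\roman*)}}

\title{Slow convergence without the Adams--Simon condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when an analytic elliptic or parabolic equation of Simon's type has a solution that tends to an equilibrium more slowly than any exponential. This happens exactly when the equilibrium is not a local maximum of the suitably signed reduced functional. We also find the fastest rate of such solutions and all their limiting profiles at that rate. In particular, we characterize the regular minimal cones that some minimal submanifold approaches logarithmically.
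\end{abstract}

\section{Introduction}

Minimal submanifolds and harmonic maps near an isolated singularity, as well as many geometric flows near an equilibrium, obey an equation of the form
\begin{equation}\label{eq:main}
\kappa u''-mu'+\cM(u)=\cR(u).
\end{equation}
Here $u(t)$ is a section of a vector bundle over a closed manifold, $-\cM$ is the gradient of an analytic functional with a critical point at $0$, $\kappa\in\{0,1\}$, $m\neq0$, and $\cR$ is a higher order term. Simon \cite{simon83,simon85} studied these equations in order to prove the uniqueness of regular tangent cones. Call a solution \emph{slow} if it tends to $0$ as $t\to\infty$, but not exponentially. At a singularity, where $t=-\log r$, this means that the tangent cone is approached at no power rate. The problem is to decide whether slow solutions exist.

The known answers involve the reduced functional $f$, an analytic function on the finite-dimensional space $K$ of Jacobi fields. Put $g=f/m$. There are no slow solutions in the integrable case $g\equiv0$, a result that goes back to Allard and Almgren \cite{AA}. Otherwise, let $g_p$ be the first nonzero homogeneous term of $g$. Adams and Simon \cite{AS} constructed a solution of size $t^{-1/(p-2)}$ when the maximum of $g_p$ on the unit sphere is positive, and the same hypothesis is used for the Yamabe flow in \cite{CCR}. Choi and Hung \cite{CH1} proved that this maximum has to be nonnegative for a slow solution to exist. They later showed that every slow solution has an algebraic rate and a limiting direction \cite{CH2}.

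To our knowledge, existence has remained undecided when the maximum is zero. If the equilibrium is not isolated, then $g_p$ has a zero on the sphere, so this is the case whenever the Adams--Simon condition fails. Minimal cones are never isolated, since they can be rotated. We close the gap, under the assumptions listed in \cref{sec:notations}.

\begin{theorem}\label{thm:exist}
Equation \eqref{eq:main} has a slow solution if and only if $0$ is not a local maximum of $g$.
\end{theorem}

Adams and Simon correct an explicit approximate solution, which their condition provides. We use instead the method by which Josz and Ouyang \cite{JO} make gradient descent converge to a prescribed nonisolated critical point. One runs the dynamics backward from points close to the target and takes a limit of the resulting orbits. A \L{}ojasiewicz length formula prevents the limit orbit from ending at some other point. Two obstacles stand in the way here.
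\begin{enumerate}
\item A parabolic equation cannot be run backward, and an elliptic one cannot be run in either direction. We therefore work on a center manifold. The flow on it is not known to be analytic or a gradient flow, but we show that it satisfies
$$|x'+\nabla g(x)|\leq C|x||\nabla g(x)|.$$
There is no additive error, so the length formula holds uniformly over all orbits.
\item Convergence to $0$ says nothing about the rate or the direction. To prescribe them, we apply the method a second time, to the rescaled variable $x/g(x)^{1/\ell}$.
\end{enumerate}

The second step leads to the following objects. For a rational number $\ell>2$, let
$$\Lambda_\ell=\left\{\lim_{i\to\infty}\frac{x_i}{g(x_i)^{1/\ell}}:\ x_i\to0,\ g(x_i)>0\right\}\subseteq K.$$
A nonzero point $w\in\Lambda_\ell$ is \emph{reachable} if some slow solution has the profile
\begin{equation}\label{eq:profile}
\lim_{t\to\infty}t^{1/(\ell-2)}u(t)=\left(\frac{|w|^2}{\ell(\ell-2)}\right)^{1/(\ell-2)}w\quad\text{in }C^2.
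\end{equation}

\begin{theorem}\label{thm:profile}
Every nonzero local minimizer of the norm on $\Lambda_\ell$, isolated or not, is reachable. Every nonzero local maximizer is a limit of reachable points.
\end{theorem}

Since $\Lambda_p=\{g_p=1\}$, the case $\ell=p$ recovers the profiles of Adams and Simon. Other values of $\ell$ give the extreme rates.

\begin{corollary}\label{cor:rates}
\leavevmode
\begin{enumerate}
\item Suppose $0$ is not a local maximum of $g$, and write $\max_{|x|=r}g(x)\sim ar^\ell$ as $r\downarrow0$. Every slow solution satisfies
$$\lim_{t\to\infty}t\,\|u(t)\|_{L^2}^{\ell-2}\geq\frac1{a\ell(\ell-2)},$$
where the limit may be infinite. Equality holds if and only if \eqref{eq:profile} holds for a point $w$ of least norm in $\Lambda_\ell$. Such points exist, and all of them are reachable.
\item Suppose $0$ is a strict local minimum of $g$ and $K\neq\{0\}$, and write $\min_{|x|=r}g(x)\sim ar^\ell$. Every slow solution is $O(t^{-1/(\ell-2)})$, and some slow solution has exactly this order.
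\end{enumerate}
\end{corollary}

For cones, we obtain the sharp form of the Allard--Almgren theorem.

\begin{corollary}\label{cor:cones}
Let $\mathbf C$ be the cone over a closed minimal submanifold $\Sigma$ of a unit sphere, and let $f$ be the reduced functional of the area at $\Sigma$. All minimal submanifolds asymptotic to $\mathbf C$ at the origin converge to it at a power rate if and only if $0$ is a local maximum of $f$. All those asymptotic to $\mathbf C$ at infinity do so if and only if $0$ is a local minimum of $f$.
\end{corollary}

For analytic gradient flows in finite dimension, convergent trajectories were found by Moussu \cite{moussu}. Their families, and the partition of these by rates, are studied topologically in \cite{NS,DS}. Haslhofer and M\"uller \cite{HM} obtain ancient Ricci flows from a limiting argument and a \L{}ojasiewicz--Simon inequality. Center manifolds for elliptic equations on cylinders are classical \cite{mielke}, and are combined with \L{}ojasiewicz's inequality in \cite{MMR}. A reduction to a perturbed gradient flow, for solutions already known to decay, underlies \cite{CH2}. The new part of \cref{thm:exist} is thus sufficiency. The proof of \cref{thm:profile} relies on an inequality of Kurdyka, Mostowski, and Parusi\'nski \cite{KMP}.

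\cref{sec:notations} fixes the setting. \cref{sec:main} constructs the reversible flow, proves \cref{thm:exist}, and then turns to the finer \cref{thm:profile} and to examples.

\section{Notations}\label{sec:notations}

Let $\Sigma$ be a closed Riemannian manifold carrying a Euclidean vector bundle with a metric connection $D$. We write $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for the $L^2$ inner product and norm of sections. Primes denote derivatives in $t$. Two assumptions are in force throughout.
\begin{enumerate}[label={\rm(A\arabic*)}]
\item The operator $-\cM$ is the $L^2$ gradient of $\cF(u)=\int_\Sigma F(\omega,u,Du)\,d\omega$, with $F$ smooth. It vanishes at $0$ and is analytic near $0$ as a map $C^{2,1/2}\to C^{0,1/2}$. The integrand satisfies the Legendre--Hadamard condition at $0$.
\item The term $\cR(u)$ is a smooth function of $(\omega,u,Du,D^2u,u',\kappa Du',\kappa u'')$. It vanishes when the last three arguments do, and its linearization at $u=0$ is zero.
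\end{enumerate}
An additional term $a(\omega,u,Du,u')\cM(u)$ in $\cR$, with $a$ vanishing at $u=0$, can be removed by multiplying the equation by $(I-a)^{-1}$. When $\kappa=0$, the case $m<0$ describes ancient solutions of a parabolic flow.

The linearization $\cL$ of $\cM$ at $0$ is elliptic, self-adjoint, and bounded above. Let $K$ be its kernel and $\Pi$ the orthogonal projection onto $K$. Open balls, closed balls, and spheres in $K$ are written $B_r$, $\overline B_r$, and $S_r$, and are centered at $0$ unless stated otherwise. The Lyapunov--Schmidt reduction \cite{simon83,AS} parametrizes the small sections $u$ with $\cM(u)\in K$ by an analytic map $\Gamma$, defined near $0$ in $K$, such that $\Pi\Gamma(x)=x$. The reduced functional is $f=\cF\circ\Gamma-\cF(0)$. It is analytic, and
\begin{equation}\label{eq:LS}
\Gamma(x)=x+O(|x|^2)\ \text{in }C^{2,1/2},\qquad \cM(\Gamma(x))=-\nabla f(x)=O(|x|^2).
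\end{equation}

Let $\|\cdot\|_{2,t}$ and $\|\cdot\|_{0,t}$ be the $C^{2,1/2}$ and $C^{0,1/2}$ norms on $[t,t+1]\times\Sigma$, taken in the parabolic sense if $\kappa=0$. Inside these norms, a section over $\Sigma$ is regarded as constant in time. In particular, the seminorm
$$[u]_t=\|u-\Pi u(t)\|_{2,t}$$
satisfies $|(\Pi u)'(t)|\leq C[u]_t$. A solution of \eqref{eq:main} on some $[t_0,\infty)\times\Sigma$ \emph{decays} if $\|u\|_{2,t}\to0$. It is slow if it decays and $\|u\|_{2,t}=O(e^{-ct})$ holds for no $c>0$. The constant $C$ may change from line to line.

\section{Main body}\label{sec:main}

The linearization of \eqref{eq:main} is $P=\kappa\partial_t^2-m\partial_t+\cL$. All we need from linear theory is the next statement, whose standard proof is recalled in the Appendix.

\begin{fact}\label{fact:linear}
There exist $\lambda,C>0$ with the following property. If $\|h\|_{0,t}=O(e^{2\lambda|t|})$, then $Pu=h$ has a solution on $\R\times\Sigma$ with $\|u\|_{2,t}=O(e^{2\lambda|t|})$. It is unique up to adding an element of $K$, and
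$$[u]_t\leq C\sup_{s\in\R}e^{-2\lambda|t-s|}\|h\|_{0,s}.$$
\end{fact}

Integrating the resulting bound on $(\Pi u)'$ gives
\begin{equation}\label{eq:weighted}
\sup_{t\in\R}\frac{\|u\|_{2,t}}{\gamma(t)}\leq C\sup_{t\in\R}\frac{\|h\|_{0,t}}{\gamma(t)}
\end{equation}
in two cases: for $\gamma(t)=e^{\lambda|t|}$ with the normalization $\Pi u(0)=0$, and for $\gamma(t)=e^{-\lambda t}$ with the normalization $\Pi u(t)\to0$ as $t\to\infty$.

\subsection{Reversing time}

The following flow plays the part that the proximal mapping has in \cite{JO}. We build it by the Lyapunov--Perron method.

\begin{lemma}\label{lem:flow}
There exist $\rho,C>0$ and a continuous flow $\phi:\R\times K\to K$, which fixes $0$ and has $C^1$ orbits, such that:
\begin{enumerate}
\item every orbit satisfies $|x'+\nabla g(x)|\leq C|x||\nabla g(x)|$ whenever $|x|\leq\rho$;
\item for every orbit $x(t)\to0$, there is a decaying solution with $\|u-x(t)\|_{2,t}=O(|x(t)|^2)$;
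\item for every decaying solution, there is an orbit $x(t)\to0$ with
$$\|u-x(t)\|_{2,t}=O(|x(t)|^2+e^{-\lambda t}).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Equation \eqref{eq:main} reads $Pu=Q(u)$, where $Q(u)=\cL u-\cM(u)+\cR(u)$ vanishes to second order. Fix a smooth function $\chi$ on $K$ that equals $1$ on $\overline B_1$ and $0$ outside $B_2$. For small $\delta>0$, let $\cB$ be the set of sections over $\R\times\Sigma$ with $[u]_t\leq\delta$ for all $t$, and put
$$\widetilde Q(u)(t)=\chi(\Pi u(t)/\delta)\,Q(u)(t).$$
We claim that, for $u,v\in\cB$ and with $C$ independent of $\delta$,
\begin{equation}\label{eq:Q}
\begin{gathered}
\|\widetilde Q(u)\|_{0,t}\leq C\delta^2,\\
\|\widetilde Q(u)-\widetilde Q(v)\|_{0,t}\leq C\min\{\delta,\|u\|_{2,t}+\|v\|_{2,t}\}\,\|u-v\|_{2,t}.
\end{gathered}
\end{equation}
Since $[u]_t\leq\delta$, there is $C_1$ such that $\widetilde Q(u)=0$ on $[t,t+1]$ whenever $\|u\|_{2,t}\geq C_1\delta$. This gives the first bound. Let $s=\|u\|_{2,t}+\|v\|_{2,t}$. If $s\leq3C_1\delta$, the product rule bounds the difference by $C(s+s^2/\delta)\|u-v\|_{2,t}$, as required. If $s>3C_1\delta$, then either both terms vanish, or $\|u-v\|_{2,t}\geq C_1\delta$ and the first bound suffices.

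Elements of $\cB$ grow at most linearly, and $\cB$ is complete for the norm $\|u\|_*=\sup_te^{-\lambda|t|}\|u\|_{2,t}$. Given $x\in K$, send $u\in\cB$ to the solution $\hat u$ of
$$P\hat u=\widetilde Q(u),\qquad\Pi\hat u(0)=x.$$
By \cref{fact:linear}, \eqref{eq:weighted}, and \eqref{eq:Q}, this is a contraction of $\cB$ if $\delta$ is small. Its fixed point $U_x$ satisfies $\|U_x-U_y\|_*\leq C|x-y|$ and $U_0=0$. The $U_x$ are precisely the solutions of $Pu=\widetilde Q(u)$ in $\cB$, so their family is invariant under time translations. Hence $\phi_t(x)=\Pi U_x(t)$ is a continuous flow, and $U_x(t+\cdot)=U_{\phi_t(x)}$.

(i) We compare $U_x$ with the constant section $\Gamma(x)$. For small $x$, the latter lies in $\cB$, and $P\Gamma(x)=\widetilde Q(\Gamma(x))-\nabla f(x)$ by (A2) and \eqref{eq:LS}. The difference $W=U_x-\Gamma(x)$ thus satisfies
$$PW=h+\nabla f(x),\qquad\Pi W(0)=0,\qquad\text{where }h=\widetilde Q(U_x)-\widetilde Q(\Gamma(x)).$$
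By \eqref{eq:weighted} and \eqref{eq:Q}, $\|W\|_*\leq C\delta\|W\|_*+C|\nabla f(x)|$. Therefore
\begin{equation}\label{eq:W}
\|U_x-\Gamma(x)\|_*\leq C|\nabla g(x)|.
\end{equation}
As $\|U_x\|_*+\|\Gamma(x)\|_*\leq C|x|$, a second use of \eqref{eq:Q} yields $\|h\|_{0,t}\leq Ce^{2\lambda|t|}|x||\nabla g(x)|$. Now $P(W+t\nabla g(x))=h$, because $\nabla g(x)\in K$ and $f=mg$. By \cref{fact:linear},
$$|(\Pi U_x)'(0)+\nabla g(x)|\leq C[W+t\nabla g(x)]_0\leq C|x||\nabla g(x)|.$$
The flow property extends this to all times.

(ii) Take $u=U_{x(0)}$. It solves \eqref{eq:main} once $|x(t)|\leq\delta$. The estimate follows from \eqref{eq:LS} and from \eqref{eq:W} at the point $x(t)$.

(iii) Multiplying $u$ by a cutoff at a late time, we obtain $\overline u\in\cB$ that equals $u$ near $t=\infty$ and $0$ near $t=-\infty$. Then $\widetilde Q(\overline u)-P\overline u$ has compact support. Let $\cB'$ be the set of $v\in\cB$ with $\sup_te^{\lambda t}\|v-\overline u\|_{2,t}<\infty$, equipped with the corresponding complete metric. Send $v\in\cB'$ to $\hat v=\overline u+z$, where
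$$Pz=\widetilde Q(v)-P\overline u,\qquad\lim_{t\to\infty}\Pi z(t)=0.$$
Since $P\hat v=\widetilde Q(v)$, we have $[\hat v]_t\leq C\delta^2\leq\delta$. The second case of \eqref{eq:weighted} then shows that this map is a contraction of $\cB'$. Its fixed point is some $U_b$, so $\|u-U_b\|_{2,t}=O(e^{-\lambda t})$. It remains to apply the estimate of (ii) to the orbit of $b$.
\end{proof}

\subsection{Existence}

Decrease $\rho$ so that $C\rho\leq1/2$ in \cref{lem:flow}(i), and so that \L{}ojasiewicz's inequality $|g|^\vartheta\leq C|\nabla g|$ holds on $\overline B_\rho$ for some $\vartheta\in(0,1)$ \cite{loj}. Orbits in $\overline B_\rho$ then satisfy
\begin{equation}\label{eq:descent}
(g\circ x)'\leq-\tfrac12|\nabla g(x)|^2,\qquad|x'|\leq\tfrac32|\nabla g(x)|.
\end{equation}
We record two consequences. First, for any $c>0$,
\begin{equation}\label{eq:exit}
\text{no orbit stays in $\overline B_\rho\cap\{g\geq c\}$ during an unbounded time interval.}
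\end{equation}
Second, $|x'|\leq-C(g(x)^{1-\vartheta})'$ where $g(x)>0$. An orbit that lies in $\overline B_\rho\cap\{g>0\}$ during $[t_1,t_2]$ thus obeys the length formula
\begin{equation}\label{eq:length}
\int_{t_1}^{t_2}|x'|\,dt\leq Cg(x(t_1))^{1-\vartheta}.
\end{equation}

\begin{proof}[Proof of \cref{thm:exist}]
A nonzero orbit never meets $0$. If it tends to $0$, then $|x'|\leq C|x|^2$ by \eqref{eq:LS} and \eqref{eq:descent}, so $|x(t)|\geq c/t$ for some $c>0$ and all large $t$. In view of \cref{lem:flow}(ii) and (iii), slow solutions exist if and only if some nonzero orbit tends to $0$. Moreover, corresponding solutions and orbits satisfy
\begin{equation}\label{eq:transfer}
\|u-x(t)\|_{2,t}=o(|x(t)|).
\end{equation}

Along such an orbit, $g$ is eventually nonincreasing and tends to $0$. It is not eventually constant, or else $x$ would be too by \eqref{eq:descent}. Hence $g(x(t))>0$ for large $t$, and $0$ is not a local maximum.

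Conversely, let $a_i\to0$ with $g(a_i)>0$. By \eqref{eq:descent} and \eqref{eq:exit}, the backward orbit of $a_i$ meets $S_\rho$. Let $b_i=\phi_{-T_i}(a_i)$ be the first meeting point, and pass to a subsequence with $b_i\to b\in S_\rho$. We have $T_i\to\infty$, since a finite cluster value $T$ would give $\phi_T(b)=0$. Fix $t\geq0$. For large $i$, \eqref{eq:length} on $[t,T_i]$ gives
$$|\phi_t(b_i)-a_i|\leq Cg(\phi_t(b_i))^{1-\vartheta}.$$
In the limit, $\phi_t(b)$ belongs to $\overline B_\rho\cap\{g\geq0\}$ and $|\phi_t(b)|\leq Cg(\phi_t(b))^{1-\vartheta}$. The right-hand side tends to $0$ as $t\to\infty$ by \eqref{eq:descent} and \eqref{eq:exit}. So the orbit of $b\neq0$ converges to $0$.
\end{proof}

\subsection{Rates and profiles}

Fix a rational number $\ell>2$. On $B_\rho\cap\{g>0\}$, where $\nabla g\neq0$, define
$$\sigma=g^{1/\ell},\qquad w=\frac x\sigma,\qquad\nu=\frac{\nabla g}{|\nabla g|},\qquad\beta=\frac1{|\nabla\sigma|},\qquad w^\top=w-\langle w,\nu\rangle\nu.$$
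The function $\tau=\log\sigma$ strictly decreases along orbits, so it can serve as a parameter. Dots denote derivatives in $\tau$. Backward in time, $w$ nearly follows the negative gradient of $|w|^2/2$ on a rescaled level set of $g$.

\begin{lemma}\label{lem:rescaled}
For every $R>0$, there exist $\alpha,\sigma_0\in(0,1]$ with $R\sigma_0<\rho$ such that, uniformly on $\{|w|\leq R,\ \sigma\leq\sigma_0\}$,
$$\beta=\langle w,\nu\rangle+O(\sigma^\alpha),\qquad\dot w=-w^\top+O(\sigma^\alpha),\qquad\dot t=-(1+O(\sigma))\frac{\beta^2\sigma^{2-\ell}}{\ell}.$$
\end{lemma}

\begin{proof}
The compact sets $\{\sigma=s,\ |w|\leq R\}$ form a subanalytic family, so we may assume that they are nonempty for all small $s>0$. By definable choice and monotonicity \cite{DM}, there is a subanalytic curve $y(s)$, of class $C^1$ for small $s$, that maximizes $|\beta-\langle w,\nu\rangle|$ on each of them. Write $y(s)=sz(s)$. As $z$ is bounded, its Puiseux expansion gives $s\,dz/ds=O(s^\alpha)$ for some $\alpha\in(0,1]$. Differentiating $\sigma(y(s))=s$ yields
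$$\beta=\langle dy/ds,\nu\rangle=\langle z,\nu\rangle+O(s^\alpha)$$
at $y(s)$. This proves the first estimate, and shows that $\beta$ is bounded.

Since $|x|\leq R\sigma$, \cref{lem:flow}(i) gives $x'=-|\nabla g|(\nu+O(\sigma))$, whence $\sigma'=-(1+O(\sigma))|\nabla g|/\beta$. Therefore
$$\dot w=\frac{dx}{d\sigma}-w=\beta\nu-w+O(\sigma)=-w^\top+O(\sigma^\alpha).$$
The last estimate follows from $\dot t=\sigma/\sigma'$ and $|\nabla g|=\ell\sigma^{\ell-1}/\beta$.
\end{proof}

\L{}ojasiewicz's inequality is replaced by the following one.

\begin{fact}[{\cite[Proposition 5.3]{KMP}}]\label{fact:KMP}
Let $H$ be a subanalytic $C^1$ function on an open subanalytic set whose closure contains $0$, and let $a\in\R$. There exist $\theta<1$ and $c,c',q>0$ such that
$$|x|^q\leq|H(x)-a|\leq c'\quad\implies\quad|x||\nabla H(x)|\geq c|H(x)-a|^\theta.$$
\end{fact}

It yields a length formula for $w$. We absorb the error terms by adding a correction to the energy, as is done in \cite{KMP,HT}.

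\begin{lemma}\label{lem:length}
For every $r>0$, there exist $\epsilon\in(0,r/4]$, constants $\alpha,\sigma_0,M>0$, and an odd increasing homeomorphism $\psi$ of $\R$ with the following property. Let
$$A=\{\,||w|-r|\leq\epsilon,\ \sigma\leq\sigma_0\},\qquad G=\tfrac12(|w|^2-r^2)-M\sigma^\alpha.$$
Then $A\cup\{0\}$ is compact, and any orbit that lies in $A$ during $[t_1,t_2]$ satisfies
$$\int_{t_1}^{t_2}|w'|\,dt\leq\psi(G(x(t_2)))-\psi(G(x(t_1))).$$
\end{lemma}

\begin{proof}
Apply \cref{lem:rescaled} with $R=2r$. Compactness follows from $R\sigma_0<\rho$. Apply also \cref{fact:KMP} to $H=g/|x|^\ell=|w|^{-\ell}$ and $a=r^{-\ell}$. We may take $c'\leq1$, $\theta\geq1/2$, and $\alpha\leq q\theta$. Let $E=(|w|^2-r^2)/2$, so that $|E|$ is comparable to $|H-a|$ on $A$. We claim that, for $\epsilon$ and $\sigma_0$ small,
\begin{equation}\label{eq:loj2}
|E|^\theta\leq C(|w^\top|+\sigma^\alpha)\quad\text{on }A.
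\end{equation}
This is clear if $|w^\top|\geq r/4$ or $|H-a|\leq|x|^q$. Otherwise $|\langle w,\nu\rangle|\geq r/2$, so $\beta\geq r/4$ by \cref{lem:rescaled}. That lemma also gives $\beta\langle w,\nu\rangle-|w|^2=-|w^\top|^2+O(\sigma^\alpha)$. Thus
$$|x||\nabla H|=\ell|w|^{-\ell-1}\left|w^\top+\frac{\beta\langle w,\nu\rangle-|w|^2}{\beta}\,\nu\right|\leq C(|w^\top|+\sigma^\alpha),$$
and \eqref{eq:loj2} follows from \cref{fact:KMP}.

Put $e=|w^\top|+\sigma^{\alpha/2}$. Since $\dot E=-|w^\top|^2+O(\sigma^\alpha)$, a large enough $M$ ensures that $\dot G\leq-e^2/2$. We also have $|\dot w|\leq Ce$, and $|G|^\theta\leq Ce$ by \eqref{eq:loj2} and $\theta\geq1/2$. Hence $|\dot w|\leq-C|G|^{-\theta}\dot G$, except at the one possible zero of $G$. Integrating, and recalling that $\tau$ decreases in time, we obtain the claim with $\psi(s)=C\operatorname{sign}(s)|s|^{1-\theta}$.
\end{proof}

The limit of $w$ determines the behavior in the original time.

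\begin{lemma}\label{lem:time}
Along a nonzero orbit $x(t)\to0$, the function $|w|$ has a limit $r\in[0,\infty]$, and
$$\lim_{t\to\infty}t|x(t)|^{\ell-2}=\frac{r^\ell}{\ell(\ell-2)}.$$
If $0<r<\infty$, then $w$ converges to a point of $\Lambda_\ell$, and the corresponding slow solutions satisfy \eqref{eq:profile} with that point.
\end{lemma}

\begin{proof}
We saw that $g(x(t))>0$ for large $t$. For each $R$, \cref{lem:rescaled} gives
\begin{equation}\label{eq:energy}
\frac{d}{d\tau}\frac{|w|^2}2=-|w^\top|^2+O(\sigma^\alpha)\quad\text{while }|w|\leq R.
\end{equation}
So $|w|^2$ can only drop by $o(1)$ during a late time interval on which $|w|\leq R$. This proves that $r$ exists.

Suppose $r<\infty$. By \eqref{eq:energy}, $|w^\top|^2$ is integrable in $\tau$ near $-\infty$. Also, $\beta^2=r^2-|w^\top|^2+o(1)$. Integrating the formula for $\dot t$ and using dominated convergence, we get
$$t\sigma^{\ell-2}=\frac1\ell\int_\tau^{\tau_0}\left(r^2-|w^\top(s)|^2+o(1)\right)e^{-(\ell-2)(s-\tau)}\,ds+o(1)\longrightarrow\frac{r^2}{\ell(\ell-2)}$$
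as $\tau\to-\infty$. Since $x=\sigma w$, the stated limit follows. If $r>0$, then $w$ has finite length by \cref{lem:length}. It therefore converges, and \eqref{eq:transfer} gives \eqref{eq:profile}.

Suppose $r=\infty$, that is, $g(x(t))=o(|x(t)|^\ell)$. For large $t$, let $s<t$ be the last earlier time at which $|x(s)|=2|x(t)|$. Then $s\to\infty$ with $t$. By the Cauchy--Schwarz inequality and \eqref{eq:descent},
$$|x(t)|^2\leq(t-s)\int_s^t|x'|^2\leq Ctg(x(s))=o(t|x(t)|^\ell).\qedhere$$
\end{proof}

\begin{proof}[Proof of \cref{thm:profile}]
Let $\overline w\neq0$ be a local extremum of the norm on $\Lambda_\ell$, and apply \cref{lem:length} with $r=|\overline w|$. Decrease $\epsilon$ so that $\overline w$ is a global extremum on $\Lambda_\ell\cap\overline B_\epsilon(\overline w)$, and let $A'=\{x\in A:|w(x)-\overline w|\leq\epsilon\}$. Choose $a_i\to0$ with $w(a_i)\to\overline w$. Then
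$$\epsilon_i=|w(a_i)-\overline w|+|\psi(G(a_i))|\longrightarrow0.$$

Suppose that $\overline w$ is a minimizer. As $x\to0$ in $A'$, all cluster values of $w(x)$ lie in $\Lambda_\ell\cap\overline B_\epsilon(\overline w)$, and so have norm at least $r$. Hence $G\geq-\eta(\sigma)$ on $A'$ for a nondecreasing function $\eta\geq0$ with $\eta(s)\to0$ as $s\downarrow0$. As long as the backward orbit of $a_i$ remains in $A'$, \cref{lem:length} shows that its points $y$ satisfy
\begin{equation}\label{eq:stable}
|w(y)-\overline w|\leq\epsilon_i+\psi(\eta(\sigma(y))).
\end{equation}
Fix $\sigma_1\in(0,\sigma_0)$ with $\psi(\eta(\sigma_1))<\epsilon/2$. For large $i$, \eqref{eq:stable} prevents the backward orbit from leaving $A'$ before $\sigma$ has increased to $\sigma_1$. By \eqref{eq:exit}, it attains this level at some point $b_i=\phi_{-T_i}(a_i)$. Along a subsequence, $b_i\to b$ with $\sigma(b)=\sigma_1$. As in the proof of \cref{thm:exist}, $T_i\to\infty$.

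Fix $t\geq0$ and let $i\to\infty$. The point $\phi_t(b)$ is nonzero and lies in the closure of $A'$, hence in $A'$. From \eqref{eq:stable} at $y=\phi_t(b_i)$, we obtain
$$|w(\phi_t(b))-\overline w|\leq\psi\big(\eta(2\sigma(\phi_t(b)))\big).$$
By \eqref{eq:exit}, $\sigma(\phi_t(b))\to0$ as $t\to\infty$. Thus $\phi_t(b)\to0$ and $w(\phi_t(b))\to\overline w$. By \cref{lem:time}, $\overline w$ is reachable.

If $\overline w$ is a maximizer, then likewise $G\leq\eta(\sigma)$ on $A'$. As long as the forward orbit of $a_i$ remains in $A'$, its points satisfy
$$|w(y)-\overline w|\leq\epsilon_i+\psi(\eta(\sigma(a_i))).$$
For large $i$, it therefore never leaves $A'$, and it tends to $0$ by \eqref{eq:exit}. By \cref{lem:time}, $w$ converges along it to a reachable point, and these points tend to $\overline w$ as $i\to\infty$.
\end{proof}

\begin{proof}[Proof of \cref{cor:rates}]
The extreme values of $g$ on $S_r$ are subanalytic in $r$ and are $O(r^3)$. In both cases the expansion thus exists, with $a>0$ and a rational $\ell\geq3$. Recall that $|w|^{-\ell}=g(x)/|x|^\ell$. In case (i), the lower limit of $|w|$ as $x\to0$ is $a^{-1/\ell}$, which is therefore the least norm on $\Lambda_\ell$. In case (ii), the upper limit is $a^{-1/\ell}$, which is the largest norm on $\Lambda_\ell$. The bounds and the case of equality follow from \cref{lem:time} and \eqref{eq:transfer}, and the existence statements from \cref{thm:profile}.
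\end{proof}

\subsection{Minimal cones and examples}

Let $\mathbf C$ be an $n$-dimensional minimal cone with smooth link $\Sigma$. A submanifold is asymptotic to $\mathbf C$ at the origin if it is parametrized there by
$$e^{-t}\Theta(t,\omega),\qquad\Theta=\frac{\omega+u(t,\omega)}{\sqrt{1+u(t,\omega)\cdot u(t,\omega)}},$$
where $u(t)$ is normal to $\Sigma$ in the sphere and $\|u\|_{2,t}\to0$. By \cite{simon83}, this holds whenever $\mathbf C$ is a multiplicity one tangent cone of a minimal submanifold at an isolated singularity. At infinity, $e^{-t}$ is replaced by $e^t$. In both cases, a power rate of convergence means exponential decay of $u$.

\begin{proof}[Proof of \cref{cor:cones}]
Let $F(\omega,u,Du)$ be the area element of $\Theta(t,\cdot)$, which satisfies (A1). Let $\xi$ be the component of $\Theta'$ normal to $\Theta(t,\Sigma)$. The area element of the submanifold is
$$e^{-mt}F\sqrt{1+\xi\cdot\xi}=e^{-mt}\left(F+\tfrac12u'\cdot u'+Z(u',u')\right),$$
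with $m=n$ at the origin and $m=-n$ at infinity. Here the bilinear form $Z$ depends smoothly on $(\omega,u,Du,u')$ and vanishes when $u$, $Du$, and $u'$ do. The Euler--Lagrange equation is \eqref{eq:main} with $\kappa=1$, and the contribution of $Z$ satisfies (A2). Now apply \cref{thm:exist} with $g=\pm f/n$.
\end{proof}

The cases added by \cref{thm:exist} do occur geometrically. Let $h(z)=O(|z|^3)$ be analytic near $0\in\R^2$, and give $S^3\times\R^2$ the metric $(1+h(z))\,ds^2_{S^3}+dz^2$ near $z=0$. Harmonic maps from a punctured ball of $\R^4$ with tangent map $\omega\mapsto(\omega,0)$ solve \eqref{eq:main} with $\kappa=1$ and $m=2$. The space $K$ is spanned by the Killing fields of $S^3$ and the constants $z$. At the map given by a rotation and a constant $z$, we have $\cM=(0,-\frac32\nabla h(z))\in K$. These maps thus form the image of $\Gamma$, and $f=3\pi^2h(z)$.

For $N\geq3$, there is a slow solution if $h=-z_2^4+z_1^{2N}$, and none if $h=-z_2^4-z_1^{2N}$. Hence no criterion in terms of a jet of fixed order is possible. Next, take
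$$h=z_1^5z_2-(z_2^2-z_1^3)^2.$$
The leading term is again $-z_2^4$, so the Adams--Simon condition fails. Near $0$, the inequality $h>0$ forces $z_2^2\sim z_1^3$, and $h=z_1^{13/2}$ on the curve $z_2=z_1^{3/2}$. \cref{cor:rates}(i) thus applies with $\ell=13/2$. It gives a harmonic map that approaches its tangent map at the exact rate $|\log r|^{-2/9}$, which is not of the form $|\log r|^{-1/(p-2)}$ with $p$ an integer.

\cref{thm:profile} does not list all reachable points, and the set $\Lambda_\ell$ alone cannot determine them. Consider the planar gradient flow $(x',y')=-\nabla g(x,y)$ with
$$g=x^6+\tfrac13y^3+cx^6y,\qquad c\in\{0,1\}.$$
In both cases $\Lambda_6$ is the $x$-axis. If $c=0$, then $(1,0)$ is reachable. If $c=1$, a decaying solution with $x\neq0$ would have $|x|\sim(24t)^{-1/4}$ and $y'=-y^2-x^6$. This requires both $y=O(1/t)$ and $y\geq\int_t^\infty x^6\geq t^{-1/2}/C$. So no point of $\Lambda_6$ is reachable.

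\section*{Appendix}

\begin{proof}[Proof of \cref{fact:linear}]
Let $(\varphi_j)$ be an orthonormal basis with $\cL\varphi_j=\mu_j\varphi_j$. Since $m\neq0$, the polynomial $\kappa z^2-mz+\mu_j$ has no root on the imaginary axis, apart from the simple root $0$ when $\mu_j=0$. As $\mu_j\to-\infty$, its roots become real and large in modulus. Choose $\lambda>0$ such that all nonzero roots satisfy $|\operatorname{Re}z|>3\lambda$.

For $\mu_j\neq0$, the operator $\kappa\partial_t^2-m\partial_t+\mu_j$ has a fundamental solution with $|k_j(t)|\leq Ce^{-3\lambda|t|}$. The constant is independent of $j$. Indeed, for large $j$, on each half-line $k_j$ is zero or a decaying exponential. Its amplitude is $1/|m|$ if $\kappa=0$, and the reciprocal of the distance between the two roots if $\kappa=1$. Define
$$(I-\Pi)u(t)=\int_\R\sum_{\mu_j\neq0}k_j(t-s)\langle h(s),\varphi_j\rangle\varphi_j\,ds.$$
The norm of this section is at most $C\int_\R e^{-3\lambda|t-s|}|h(s)|\,ds$. On $K$, the function $y=(\Pi u)'$ must solve $\kappa y'-my=\Pi h$. Take $y=-\Pi h/m$ if $\kappa=0$, and the convolution of $\Pi h$ with the decaying fundamental solution if $\kappa=1$. Let $\Pi u$ be any primitive of $y$. Then $Pu=h$ in the sense of distributions, and
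$$\sup_{|t'-t|\leq2}|u(t')-\Pi u(t)|\leq C\sup_{s\in\R}e^{-2\lambda|t-s|}\|h\|_{0,s}.$$
The section $u-\Pi u(t)$ solves the same equation. Interior Schauder estimates for strongly elliptic systems if $\kappa=1$, or for parabolic systems in the appropriate time direction if $\kappa=0$, give the bound on $[u]_t$. The growth bound follows by integrating $y$. Finally, if $Pu=0$ and $u$ has the stated growth, then each coefficient $\langle u,\varphi_j\rangle$ solves a homogeneous equation and is $O(e^{2\lambda|t|})$. It therefore vanishes if $\mu_j\neq0$, and is constant if $\mu_j=0$.
\end{proof}

\end{document}
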